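\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The scaling hypothesis for Smoluchowski's coagulation equation\\ with kernels locally close to constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for homogeneous coagulation kernels that are close to a constant only where the two cluster sizes are comparable. The degree $\lambda$ need not be zero, and the kernel may vanish or blow up like a power when one size tends to zero. The product kernels $(xy)^{\lambda/2}$ with small $\lambda$ are included. For these kernels there is exactly one self-similar profile of unit mass, and after rescaling it attracts every solution of finite mass. Fat-tailed profiles are also unique, and they attract all solutions with regularly varying data. For sufficiently heavy tails no closeness to a constant is needed: uniqueness and convergence hold for every non-decreasing $C^1$ kernel of degree $\lambda\in(0,1)$.
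\end{abstract}

\section{Introduction}

The size distribution $f_t(x)$ of clusters that merge in pairs at a rate $K(x,y)$ is governed by Smoluchowski's equation
\begin{equation}\label{smol}
\partial_t f_t(x)=\frac12\int_0^x K(x-y,y)f_t(x-y)f_t(y)\dd y-f_t(x)\int_0^\infty K(x,y)f_t(y)\dd y .
\end{equation}
Most kernels of interest are homogeneous. The model family is
\begin{equation}\label{model}
K(x,y)=x^\mu y^\nu+x^\nu y^\mu ,
\end{equation}
of degree $\lambda=\mu+\nu$. Following van Dongen and Ernst \cite{DE}, a kernel is of class I, II or III if $K(x,1)$ behaves near $x=0$ like a positive, zero or negative power of $x$. The scaling hypothesis asserts that solutions approach, after rescaling, a unique self-similar profile.

For $K=2$ this was settled by Menon and Pego \cite{MP}. There is one profile for each tail exponent $\rho\in(0,1]$, where $\rho=1$ corresponds to finite mass, and its domain of attraction is described by regular variation. For many non-solvable kernels profiles are known to exist, with finite mass \cite{EMR,FL05} and with fat tails \cite{NV13,NTV16}. Niethammer, Throm and Vel\'azquez \cite{NTV15} proved uniqueness of the finite mass profile for $K=2+\eps W$, with $W$ analytic, of degree zero and possibly unbounded. Throm removed the analyticity \cite{Thr19} and, for analytic $W$, proved uniqueness of fat-tailed profiles \cite{Thr17}. Lauren\c{c}ot \cite{Lau} obtained uniqueness for \eqref{model} with $\mu=\nu<0$.

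Less is known about convergence. Leaving aside the solvable kernels and the diagonal kernel \cite{LNV}, the only published result we know of is due to Ca\~nizo and Throm \cite{CT}. It concerns $K=2+\eps W$ with $W$ bounded and of degree zero, and data with a finite moment of order larger than one. The admissible size of $\eps$ depends on a bound for the data.

The goal of this article is to prove convergence for kernels of all three classes, of small but not necessarily vanishing degree, and for all data with finite mass or regularly varying tails.

We work with non-negative measures on $(0,\infty)$, so the discrete equation is included. We write
\[
\bar f(x)=f((x,\infty)),\qquad m_f(R)=\int\min\{x,R\}f(\mathrm dx)=\int_0^R\bar f\dd x,\qquad p_f(R)=\int_{(0,R]}xf(\mathrm dx).
\]
A \emph{test function} is a bounded Lipschitz function $\varphi$ on $[0,\infty)$ with $\varphi(0)=0$, and $f^n\rightharpoonup f$ means that $\int\varphi f^n\to\int\varphi f$ for all test functions. Put $D\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. A \emph{solution} on a time interval is a family of measures $f_t$ with $m_{f_t}(1)<\infty$ such that $\iint K\min\{x,y,1\}f_tf_t$ is locally integrable in $t$ and
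\begin{equation}\label{weak}
\int\varphi f_t-\int\varphi f_s=\frac12\int_s^t\iint K(x,y)D\varphi(x,y)f_r(\mathrm dx)f_r(\mathrm dy)\dd r
\end{equation}
for all test functions. By \eqref{weak}, $m_{f_t}(R)$ is non-increasing in $t$. A solution on $(0,\infty)$ therefore has a \emph{trace} $m_0(R)=\lim_{t\downarrow0}m_{f_t}(R)$. If it starts from a measure $f_0$, then $m_0=m_{f_0}$.

Let $K$ have degree $\lambda$. For $T,\sigma>0$ we define the measure $\RR_{T,\sigma}f$ by
\[
\int\varphi\,\RR_{T,\sigma}f=T\sigma^\lambda\int\varphi(x/\sigma)f(\mathrm dx).
\]
If $(f_t)$ is a solution, so is $(\RR_{T,\sigma}f_{Tt})$. Let $\rho\in(\lambda,1]$ and $v=1/(\rho-\lambda)$. We call $g$ a \emph{$\rho$-profile} if
\begin{equation}\label{profile}
f_t=\RR_{1/t,\,t^{-v}}\,g\ \text{ is a solution on }(0,\infty)\qquad\text{and}\qquad\lim_{R\to\infty}R^{\rho-1}m_g(R)=1 .
\end{equation}
In terms of densities, $f_t(x)=t^{-(1+\rho)v}g(x/t^v)$. A $1$-profile has mass one, and for $\rho<1$ the tail $\bar g$ decays like $x^{-\rho}$. We say that \emph{the scaling hypothesis holds for the exponent $\rho$} if the following two statements are true.
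\begin{itemize}
\item[(i)] There is exactly one $\rho$-profile $g$.
\item[(ii)] Let $f$ be a solution on $(0,\infty)$ whose trace is finite and regularly varying at infinity with index $1-\rho$. Let $\sigma(t)\to\infty$ be such that $t\sigma(t)^{\lambda-1}m_0(\sigma(t))\to1$. Then $\RR_{t,\sigma(t)}f_t\rightharpoonup g$ as $t\to\infty$.
\end{itemize}
Such a function $\sigma$ always exists, since $\sigma^{1-\lambda}/m_0(\sigma)$ is continuous and tends to infinity. For data of finite mass $M>0$, statement (ii) with $\rho=1$ is the classical hypothesis
\[
M^{-1}\sigma(t)^2f_t(\sigma(t)x)\rightharpoonup g(x),\qquad \sigma(t)=(Mt)^{1/(1-\lambda)} .
\]

We always assume that
\begin{equation}\label{K0}
K\in C^1((0,\infty)^2)\text{ is positive, symmetric and homogeneous of degree }\lambda,\quad K(1,1)=2 .
\end{equation}
The last condition only fixes the unit of time. Next we require, for some $\beta\in(0,1)$, that
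\begin{equation}\label{K1}
|\lambda|\le\beta\qquad\text{and}\qquad|x\partial_xK(x,y)|\le\beta K(x,y)\quad\text{for all }x,y>0 .
\end{equation}
Concerning the origin we assume that, for some $A\ge1$ and $\alpha\ge0$ and all $x\in(0,1]$,
\begin{equation}\label{K2}
K(x,1)\ge A^{-1}x^\alpha\qquad\text{and, if }\alpha>0,\qquad K(x,1)\le Ax^\alpha .
\end{equation}
The case $\alpha>0$ is class I, and $\alpha=0$ covers classes II and III. Closeness to the constant kernel is required only for comparable sizes:
\begin{equation}\label{K3}
|x\partial_xK(x,y)|\le\eps K(x,y)\qquad\text{if }\eps\le x/y\le1/\eps .
\end{equation}
Here $\eps\in(0,1)$. By Euler's identity, \eqref{K3} implies $|\lambda|\le2\eps$.

\begin{theorem}\label{T1}
For every $\beta\in(0,1)$ and $A\ge1$ there are $\eps,c>0$ with the following property. If $K$ satisfies \eqref{K0}--\eqref{K3}, then the scaling hypothesis holds for every exponent $\rho\in(\beta,1]$. Moreover, if a solution starts from a non-zero measure with finite first and second moments, and $g$ is the $1$-profile, then with $\sigma(t)=(Mt)^{1/(1-\lambda)}$
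\begin{equation}\label{rate}
\int_0^\infty\big|\overline{\RR_{t,\sigma(t)}f_t}-\bar g\big|\dd x=O(t^{-c})\qquad\text{as }t\to\infty .
\end{equation}
\end{theorem}

For heavy tails no closeness to a constant is needed.

\begin{theorem}\label{T2}
For every $\lambda_1\in(0,1)$ there is $\delta\in(0,1-\lambda_1)$ with the following property. If $K$ satisfies \eqref{K0} with $0<\lambda\le\lambda_1$ and is non-decreasing in each variable, then the scaling hypothesis holds for every exponent $\rho\in(\lambda,\lambda+\delta]$.
\end{theorem}

For small degrees the two ranges of exponents overlap.

\begin{corollary}\label{Cor}
For every $A\ge1$ there is $\lambda_0>0$ such that the scaling hypothesis holds for all $\rho\in(\lambda,1]$ whenever $K$ is non-decreasing and satisfies \eqref{K0} and \eqref{K2} with $0<\lambda\le\lambda_0$. In particular this is true for the product kernel $2(xy)^{\lambda/2}$ with small $\lambda>0$.
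\end{corollary}

\begin{remark}
Theorem~\ref{T1} applies to \eqref{model} for all small $|\mu|$ and $|\nu|$, whatever their signs. It also applies, after normalisation, to $2+\eps'W$ with small $\eps'$, if $W\ge0$ is symmetric, of degree zero and satisfies $|x\partial_xW|\le\beta W+C$. By Cauchy's estimates the perturbations in \cite{NTV15} have this property. Hence the uniqueness theorem of that paper is a special case (see also Remark~\ref{R:def}).
\end{remark}

\begin{remark}
For finite mass the result is perturbative, and we do not compute $\eps$. We make no claim for the Brownian kernel, or for finite mass solutions with a product kernel of arbitrary degree. We also need one derivative of $K$, whereas \cite{CT,Thr19} allow continuous perturbations. For its class of kernels, \cite{CT} gives convergence of the densities in $L^1$, with an explicit rate.
\end{remark}

In Section~\ref{S:ideas} we describe the method and introduce the norms. Section~\ref{S:main} states the key estimates and deduces the theorems from them. Sections~\ref{S:bounds}--\ref{S:power} prove the estimates that rely only on \eqref{K0} and \eqref{K1}, and treat exponents $\rho$ away from one. The case of finite mass requires lower bounds for the profile near the origin, which are obtained in Section~\ref{S:lower} and used in Section~\ref{S:harris}.

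\section{Main ideas, basic definitions and notation}\label{S:ideas}

From now on \eqref{K0} and \eqref{K1} hold, $\rho\in(\beta,1]$ and $v=1/(\rho-\lambda)\ge\frac12$. We write $x\wedge y$ and $x\vee y$ for minimum and maximum, and $\lambda_+=\lambda\vee0$. By \eqref{K1}, multiplying one argument of $K$ by $q\ge1$ changes $K$ by at most a factor $q^\beta$. In particular, with $a=\beta-\lambda_+\ge0$ and $b=a+\lambda\in[0,\beta]$,
\begin{equation}\label{Kup}
K(x,y)\le2\min\{x^\lambda,y^\lambda\}(y/x)^\beta=2x^{-a}y^b\qquad\text{for }x\le y .
\end{equation}
A solution in self-similar variables is denoted by $\hat f_t=\RR_{t,t^v}f_t$.

\subsection{Rewriting the equation}

Given two solutions $f$ and $g$, let $H=\bar f-\bar g$ and $F=\frac12(f+g)$. If $\varphi(x)=\int_0^x\zeta$, then
\[
D\varphi(x,y)=\int_0^\infty\zeta(u)e_{x,y}(u)\dd u,\qquad e_{x,y}=\one_{(x\vee y,\,x+y)}-\one_{(0,\,x\wedge y)} .
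\]
A formal integration by parts in \eqref{weak} gives
\[
\frac{\mathrm d}{\mathrm dt}\int\zeta H\dd x=\iint H(x)\Big[K(x,y)\big(\zeta(x+y)-\zeta(x)\big)+\partial_xK(x,y)D\varphi(x,y)\Big]\dd x\,F(\mathrm dy).
\]
The first term in the bracket generates a Markov jump process, whatever $F$ may be. The second is small under \eqref{K3}, except for partners $y\gg x$. There it is dominated by the first term, because $\beta<1$. We therefore do not linearise around the profile of the constant kernel, and we never need to know that $f$ is close to $g$.

For a weight $\omega>0$ this leads to the expressions
\begin{align*}
\ell_\omega(x,y)&=K(x,y)\big(\omega(x+y)-\omega(x)\big)+|\partial_xK(x,y)|\int_0^\infty\omega\,|e_{x,y}|\dd u,\\
\LL_F\omega(x)&=-vx\omega'(x)-v(1-\rho)\omega(x)+\int\ell_\omega(x,y)F(\mathrm dy).
\end{align*}
Both are linear in $\omega$. The terms containing $v$ come from the passage to self-similar variables.

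\subsection{Results and ideas from earlier work}\label{S:earlier}

Besides Schauder's fixed point theorem we use two known facts.

First, every finite measure with compact support in $(0,\infty)$ is the initial value of a solution on $[0,\infty)$. Indeed, by \cite[Theorem~2.1]{Nor} there is a global mass-conserving solution if the kernel is bounded by both $C(x+y)$ and $C^2xy$ and the datum has finite first and second moments. For a datum supported in $[\delta,\infty)$ we apply this to $K\one_{\{x,y\ge\delta\}}$. The solution remains supported in $[\delta,\infty)$.

Second, we use Potter's bound \cite[Theorem~1.5.6]{BGT}. If $m_0$ is non-decreasing and regularly varying with index $1-\rho$, and $r<\rho$, then for large $\sigma$
\begin{equation}\label{potter}
m_0(\sigma R)\le2m_0(\sigma)\max\{1,R^{1-r}\}\qquad\text{for all }R>0 .
\end{equation}

Several ideas are borrowed, although we prove all that we need. Weighted $L^1$ distances between tail functions were used by Fournier and Lauren\c{c}ot \cite{FL06} to prove well-posedness of \eqref{smol}. Profiles were constructed as fixed points of the rescaled flow in \cite{EMR,FL05}, and our invariant set is modelled on that of \cite{NV13}. Section~\ref{S:harris} adapts the proof of Harris' ergodic theorem given by Hairer and Mattingly \cite{HM}.

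\subsection{The invariant set and the norms}

Put
\[
C_0=2(1-2^{\beta-1})^{-2},\qquad\gamma=\tfrac14(1-\beta)(\rho-\lambda).
\]
Let $\CC$ be the convex set of all measures $f$ such that
\begin{equation}\label{defC}
p_f(R)\le C_0R^{1-\lambda},\qquad R^{1-\rho}(1-C_1R^{-\gamma})\le m_f(R)\le R^{1-\rho}\qquad\text{for all }R>0 .
\end{equation}
The constant $C_1\ge2$ is fixed in \eqref{loss} below. It depends only on $\beta$ and on a lower bound for $\rho-\beta$. Since $xf((x,2x])\le\min\{p_f(2x),m_f(x)\}$, every $f\in\CC$ satisfies
\begin{equation}\label{block}
f((x,2x])\le4C_0x^{-s}\qquad\text{for all }x>0\text{ and }s\in[\lambda,\rho].
\end{equation}
Integrals against $f$ will always be estimated by summing \eqref{block} over dyadic intervals. For instance, $\bar f(x)\le C_sx^{-s}$ for every positive $s\in[\lambda,\rho]$.

A locally Lipschitz weight $\omega>0$ is called \emph{admissible} if
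\[
|x\omega'|\le C\omega\quad\text{and}\quad\omega\le C(x^{\kappa_1-1}+x^{\kappa_2-1})\quad\text{for some }\kappa_1,\kappa_2\in(\beta,\rho+\gamma/2).
\]
For such a weight we set $\|f-g\|_\omega=\int_0^\infty|\bar f-\bar g|\,\omega\dd x$.

\begin{lemma}\label{L:C}
If $\omega$ is admissible, then $\CC$ is bounded and compact with respect to $\|\cdot\|_\omega$. Moreover $\int_0^\infty(\bar f-\bar g)\dd x=0$ for all $f,g\in\CC$.
\end{lemma}

\begin{proof}
Let $f\in\CC$, $x\ge1$ and $d=\frac12x^{1-\gamma/2}$. As $\bar f$ is non-increasing,
\[
m_f(x+d)-m_f(x)\le d\,\bar f(x)\le m_f(x)-m_f(x-d).
\]
With \eqref{defC} this gives
\[
|\bar f(x)-(1-\rho)x^{-\rho}|\le C\big(dx^{-1-\rho}+d^{-1}x^{1-\rho-\gamma}\big)\le Cx^{-\rho-\gamma/2}.
\]
Hence $|\bar f-\bar g|\le C\min\{x^{-\beta},x^{-\rho-\gamma/2}\}$ for $f,g\in\CC$, and this function is integrable against $\omega$. Compactness follows from Helly's theorem and dominated convergence. The bounds \eqref{defC} pass to the limit because $p_f(R)=m_f(R)-R\bar f(R)$.

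The last assertion will be used, and is claimed, only when $\rho+\gamma/2>1$. Then $\bar f-\bar g$ is integrable, and $|m_f(R)-m_g(R)|\le C_1R^{1-\rho-\gamma}\to0$ as $R\to\infty$.
\end{proof}

\begin{lemma}\label{L:int}
Let $F_1,F_2$ be measures with $F_i((x,2x])\le C_sx^{-s}$ for all $x>0$ and $s\in(\lambda_+,\rho]$. If $\kappa\in(\beta,\rho+\gamma)$, then
\[
\iint K(x,y)(x\wedge y)\big(x^{\kappa-1}+y^{\kappa-1}\big)F_1(\mathrm dx)F_2(\mathrm dy)<\infty .
\]
The integral converges uniformly over all such measures with given constants $C_s$.
\end{lemma}

\begin{proof}
By symmetry let $x\le y$. By \eqref{Kup} the integrand is at most $2x^{\kappa-a}y^b+2x^{1-a}y^{b+\kappa-1}$. In both monomials $x^{q_1}y^{q_2}$ we have
\[
q_1>\lambda_+,\qquad q_2<\rho,\qquad 2\lambda_+<q_1+q_2=\kappa+\lambda<2\rho .
\]
Take $s$ close to $\lambda_+$ for sizes below one and $s=\rho$ for sizes above one. The dyadic sums over $x\le y\le1$, over $x\le1\le y$ and over $1\le x\le y$ then converge geometrically.
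\end{proof}

\subsection{The region of small sizes}

For $\omega=x^{\kappa-1}$ with $\rho<\kappa<1$ the rescaling contributes the damping $-v(\kappa-\rho)\omega$ to $\LL_F\omega$. This suffices when $\rho$ stays away from one.

For $\rho=1$ the same weights produce growth. It has to be compensated by the jumps, that is, by the absorption of small clusters into much larger ones. In class I the absorption rate of a general solution can be arbitrarily small, because $K(x,y)\to0$ as $x\to0$. However, if we compare with a profile $g$, then $F\ge g/2$. Thus a lower bound is needed for one profile only.

For a fixed product kernel, lower bounds near the origin were proved in \cite{NV11}. We need a bound that is uniform as $\alpha\to0$, although in this limit the profile is expected to break up into widely separated peaks \cite{MNV}. This bound is Proposition~\ref{P:lower}(c).

\section{Uniqueness of profiles and convergence}\label{S:main}

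\subsection{Main estimates}

The first proposition collects the a priori bounds. Its proof is in Section~\ref{S:bounds}.

\begin{proposition}[Uniform bounds]\label{P:bounds}\leavevmode
\begin{itemize}
\item[(a)] Let $f^n$ be solutions on $(0,\infty)$ whose traces converge pointwise to $m_0$ and are bounded by $Q\max\{1,R^{1-r}\}$, with fixed $Q>0$ and $r\in(\beta,1]$. Then, along a subsequence, $f^n_t\rightharpoonup f_t$ for all $t>0$, where $f$ is a solution with trace $m_0$.
\item[(b)] If the trace of a solution satisfies $R^{1-\rho}(1-(R_*/R)^\gamma)\le m_0(R)\le R^{1-\rho}$ for some $R_*\ge0$ and all $R$, then $\hat f_t\in\CC$ whenever $t^v\ge R_*$.
\item[(c)] The set $\CC$ is not empty. Each of its elements is the value at $t=1$ of a solution on $[1,\infty)$, and every such solution satisfies $\hat f_t\in\CC$ for all $t\ge1$.
\end{itemize}
\end{proposition}

Applied to truncated data, part (a) also shows that a solution exists for each initial measure covered by Theorems~\ref{T1} and \ref{T2}. The next proposition, proved in Section~\ref{S:diff}, justifies the formal computation above.

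\begin{proposition}[Differential inequality]\label{P:diff}
Let $f,g$ be two solutions as in Proposition~\ref{P:bounds}(c) and let $\omega$ be admissible. For $t=e^\tau$ let $H$ be the difference of the tail functions of $\hat f_t$ and $\hat g_t$, and let $F=\frac12(\hat f_t+\hat g_t)\in\CC$. Then $E(\tau)=\int|H|\omega\dd x$ is locally absolutely continuous, and for almost every $\tau$
\[
E'(\tau)\le\int|H|\,\LL_F\omega\dd x-\DD,
\]
where
\[
\DD=\iint K(x,y)\,\omega(x+y)\big(|H(x)|-H(x)\sgn H(x+y)\big)\dd x\,F(\mathrm dy)\ge0 .
\]
\end{proposition}

The following two consequences are derived in Section~\ref{S:power}.

\begin{proposition}[Existence of a profile]\label{P:exist}
The solution in Proposition~\ref{P:bounds}(c) is unique, so that $S_\tau f_1=\hat f_{e^\tau}$ defines a semigroup on $\CC$. This semigroup has a stationary point $g$, and $g$ is a $\rho$-profile.
\end{proposition}

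We fix such a $g$. We say that $g$ \emph{attracts} $\CC$ if, for some admissible $\omega$ and some $c>0$,
\begin{equation}\label{attract}
\|S_\tau f-g\|_\omega\le e^{-c\tau}\|f-g\|_\omega\qquad\text{for all }f\in\CC,\ \tau\ge0 .
\end{equation}

\begin{proposition}[Contraction for $\rho$ away from one]\label{P:heavy}
Let $\rho<\kappa<1$. There is a number $\Gamma\ge0$ such that $g$ attracts $\CC$ if $\Gamma<v(\kappa-\rho)$. If $\beta\le\beta_1<\kappa$, then $\Gamma\le C(\beta_1,\kappa)$. If \eqref{K3} holds, then $\Gamma\le C(\beta,\kappa)\eps^{\kappa-\beta}$.
\end{proposition}

The last two propositions concern exponents close to one. They are proved in Sections~\ref{S:lower} and \ref{S:harris}.

\begin{proposition}[Lower bounds for the profile]\label{P:lower}
Assume \eqref{K2}, and let $|\lambda|,\alpha\le\frac18$ and $\rho\ge(3+\beta)/4$. There are constants $c_0>0$ and $0<r_0<1<R_0$, depending only on $\beta$ and $A$, such that:
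\begin{itemize}
\item[(a)] $g([r_0,R_0])\ge c_0$.
\item[(b)] $g$ has a density. For each $R>2R_0$ it is bounded below on $[2R_0,R]$ by a positive constant depending only on $\beta$ and $R$.
\item[(c)] $\int_{y\ge Lx}K(x,y)g(\mathrm dy)\ge c_0L^{-\alpha}$ for all $L\ge1$ and $x\le r_0/L$.
\end{itemize}
\end{proposition}

\begin{proposition}[Contraction for $\rho$ close to one]\label{P:light}
There are $\theta\in(0,1-\beta)$ and $\eps,c>0$, depending only on $\beta$ and $A$, with the following property. If \eqref{K2} and \eqref{K3} hold and $\rho\in[1-\theta,1]$, then \eqref{attract} holds with this $c$ and an admissible weight $\omega\ge1$.
\end{proposition}

\subsection{Proof of Theorems~\ref{T1} and \ref{T2}}

We first show that the scaling hypothesis holds for the exponent $\rho$ whenever $g$ attracts $\CC$.

Let $f$ be a solution with trace $R^{1-\rho}$. By Proposition~\ref{P:bounds}(b), $\hat f_t\in\CC$ for all $t>0$. By scale invariance and uniqueness, $\hat f_t=S_\tau\hat f_{te^{-\tau}}$ for all $\tau\ge0$. Since $\CC$ is bounded, letting $\tau\to\infty$ in \eqref{attract} gives
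\begin{equation}\label{rigid}
\hat f_t=g\qquad\text{for all }t>0 .
\end{equation}
The solution \eqref{profile} generated by any $\rho$-profile has trace $R^{1-\rho}$. This proves (i).

Now let $f$ and $\sigma$ be as in (ii), let $t_n\to\infty$ and put $\sigma_n=\sigma(t_n)$. The solutions $f^n_t=\RR_{t_n,\sigma_n}f_{t_nt}$ have traces
\[
t_n\sigma_n^{\lambda-1}m_0(\sigma_nR)\to R^{1-\rho}.
\]
By \eqref{potter} with $r\in(\beta,\rho)$, Proposition~\ref{P:bounds}(a) applies. By \eqref{rigid}, a subsequence of $f^n_1$ converges to $g$. As $(t_n)$ was arbitrary, (ii) follows.

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\theta$ from Proposition~\ref{P:light}, which covers $\rho\ge1-\theta$. For $\rho\in(\beta,1-\theta)$ choose $\kappa=1-\theta/2$, so that $v(\kappa-\rho)\ge\theta/4$. Proposition~\ref{P:heavy} applies once $C(\beta,\kappa)\eps^{\kappa-\beta}<\theta/4$, and this condition does not involve $\rho$.

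For \eqref{rate} we may rescale so that $M=1$. If $M_2$ is the second moment of $f_0$, then
\[
0\le1-m_0(R)\le\min\{1,M_2/R\}\le(M_2/R)^\gamma .
\]
By Proposition~\ref{P:bounds}(b), $\hat f_t\in\CC$ for $t^v\ge M_2$. Now \eqref{rate} follows from Proposition~\ref{P:light}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Euler's identity gives $0\le x\partial_xK\le\lambda K$, so \eqref{K1} holds with $\beta=\lambda$. With $\kappa=(1+\lambda_1)/2$ we have $\Gamma\le C(\lambda_1)$. If $\rho-\lambda\le\delta\le(1-\lambda_1)/4$, then $v(\kappa-\rho)\ge(1-\lambda_1)/(4\delta)$. This exceeds $\Gamma$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
Take $\delta$ from Theorem~\ref{T2} with $\lambda_1=\frac12$, and $\eps$ from Theorem~\ref{T1} with $\beta=\delta$. If $\lambda\le\min\{\delta,\eps\}$, then \eqref{K1} and \eqref{K3} hold. The two theorems cover $(\lambda,\lambda+\delta]$ and $(\delta,1]$.
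\end{proof}

\section{Uniform bounds -- Proof of Proposition~\ref{P:bounds}}\label{S:bounds}

\begin{lemma}\label{L:mass}
Let $f$ be a solution on $[s,\infty)$ and let $s_0\le s$. Suppose that
\[
p_{f_t}(R)\le\frac{C_0R^{1-\lambda}}{t-s_0}\qquad\text{for all }R>0
\]
holds at $t=s$, which is no condition if $s_0=s$. Then it holds for all $t>s$. In particular, every solution on $(0,\infty)$ satisfies $p_{f_t}(R)\le C_0R^{1-\lambda}/t$.
\end{lemma}

\begin{proof}
Write $p(t,R)=p_{f_t}(R)$. We use test functions $\varphi=x\psi$, where $\psi$ is non-increasing and decreases to $\one_{[0,R]}$. Then $D\varphi\le0$. On $(R/2,R]^2$ we have $D\varphi\to-(x+y)$ and $K\ge R^\lambda/2$. Fatou's lemma gives, for $t_1<t_2$,
\[
p(t_2,R)-p(t_1,R)\le-\tfrac12R^{\lambda-1}\int_{t_1}^{t_2}\big(p(t,R)-p(t,R/2)\big)^2\dd t .
\]
Fix $\eta>0$ and let $P(t,R)=\eta+C_0R^{1-\lambda}/(t-s_0)$. For small $R$ we have $p(t,R)\le p(s,R)\le\eta\le P(t,R)$.

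Suppose that $p(\cdot,R/2)\le P(\cdot,R/2)$. At any time at which $p(t,R)>P(t,R)$, the choice of $C_0$ gives
\[
\tfrac12R^{\lambda-1}\big(p(t,R)-p(t,R/2)\big)^2\ge\frac{(1-2^{\lambda-1})^2C_0^2R^{1-\lambda}}{2(t-s_0)^2}\ge-\partial_tP(t,R).
\]
So $p(\cdot,R)-P(\cdot,R)$ does not increase while it is positive. It is negative near $t=s$ and has no upward jumps. Hence $p(\cdot,R)\le P(\cdot,R)$. By induction this holds for all $R$, and we let $\eta\to0$. For the last claim let $s_0=s\to0$.
\end{proof}

Next we estimate $\Psi_f(R)=-\frac12\iint K\,D(\min\{\cdot,R\})ff$, which is the rate at which $m_f(R)$ decreases. Put $\chi=(3+\beta)/4<1$, so that $\gamma=(1-\chi)(\rho-\lambda)$.

\begin{lemma}\label{L:flux}
Let $r\in(\beta,1]$. Suppose that $p_f(x)\le C_0x^{1-\lambda}/t$ and $m_f(x)\le Q\max\{1,x^{1-r}\}$ for all $x$. Then $\Psi_f(R)\le C(1+t^{-\chi})$, where $C$ depends only on $\beta$, $Q$, $R$ and a lower bound for $r-\beta$.
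\end{lemma}

\begin{proof}
For $x\le y$ we have $|D(\min\{\cdot,R\})(x,y)|\le\min\{x,R\}\one_{\{y>R/2\}}$. By \eqref{Kup},
\[
\Psi_f(R)\le2\int_{y>R/2}y^bf(\mathrm dy)\int x^{-a}\min\{x,R\}f(\mathrm dx).
\]
We have $\bar f(x)\le Q\max\{x^{-1},x^{-r}\}$ and $b\le\beta<r$. So the first factor is bounded, and so is the part $x>1$ of the second. For $x\le1$ we interpolate between the two assumptions and obtain
\[
x^{1-a}f((x,2x])\le Cx^{1-a}(x^{-\lambda}/t)^\chi x^{-(1-\chi)}=Ct^{-\chi}x^{\chi(1-\lambda)-a}.
\]
The exponent equals $1-b-(1-\chi)(1-\lambda)\ge(1-\beta)/2$, so the dyadic sum converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bounds}]
(a) By Lemma~\ref{L:mass}, $f^n_t((x,2x])\le C(s)\min\{x^{-\lambda},x^{-r}\}$ for $t\ge s>0$. Hence the integrals $\int\min\{x,1\}f^n_t$ converge at zero and at infinity uniformly in $n$ and $t\ge s$. The same is true of $\iint K\min\{x,y,1\}f^n_tf^n_t$, by Lemma~\ref{L:int} with $\rho$ and $\kappa$ both replaced by $r$.

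For each test function, $t\mapsto\int\varphi f^n_t$ is therefore Lipschitz on $[s,\infty)$, uniformly in $n$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence with $f^n_t\rightharpoonup f_t$ for all $t>0$. The uniform convergence of the integrals allows us to pass to the limit in \eqref{weak}. Finally, Lemma~\ref{L:flux} gives $0\le m_0^n(R)-m_{f^n_t}(R)\le C(t+t^{1-\chi})$, so $f$ has trace $m_0$.

(b) The statement $\hat f_t\in\CC$ means that, for all $R$,
\begin{gather}
p_{f_t}(R)\le C_0R^{1-\lambda}/t,\qquad m_{f_t}(R)\le R^{1-\rho},\label{upper}\\
m_{f_t}(R)\ge R^{1-\rho}\big(1-C_1(t^v/R)^\gamma\big).\label{lowerm}
\end{gather}
Consider a solution satisfying \eqref{upper}. Fix $R$ and let $t\le T=R^{\rho-\lambda}$. The measure $\RR_{T,R}f_t$ satisfies the assumptions of Lemma~\ref{L:flux} with $Q=1$, $r=\rho$ and $t/T$ in place of $t$. Hence
\[
\Psi_{f_t}(R)=R^{1-\rho}T^{-1}\Psi_{\RR_{T,R}f_t}(1)\le CR^{1-\rho}T^{-1}(t/T)^{-\chi}.
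\]
Integrating in time we find a constant $C_1\ge2$ such that
\begin{equation}\label{loss}
m_{f_s}(R)-m_{f_t}(R)\le\tfrac12C_1R^{1-\rho-\gamma}\big(t^{v\gamma}-s^{v\gamma}\big)\qquad\text{if }s\le t\text{ and }t^v\le R .
\end{equation}
This is the constant in \eqref{defC}. In the situation of (b), \eqref{upper} follows from Lemma~\ref{L:mass} and the monotonicity of $m_{f_t}$. Estimate \eqref{lowerm} is trivial for $R\le t^v$, and otherwise it follows from \eqref{loss} with $s\to0$.

(c) Apply (a) to the solutions with data $\rho(1-\rho)x^{-1-\rho}\one_{[1/n,n]}\dd x$ if $\rho<1$, and with data $n\delta_{1/n}$ if $\rho=1$. The limit has trace $R^{1-\rho}$, so $\CC\ne\emptyset$ by (b).

Given $f_1\in\CC$, the solutions starting at $t=1$ from $\one_{[1/n,n]}f_1$ satisfy \eqref{upper}, by Lemma~\ref{L:mass} with $s=1$ and $s_0=0$. So the argument for (a) works on $[1,\infty)$ and yields a solution starting from $f_1$. Any such solution satisfies \eqref{upper} for the same reason, and \eqref{lowerm} by \eqref{loss} with $s=1$.
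\end{proof}

\section{The differential inequality -- Proof of Proposition~\ref{P:diff}}\label{S:diff}

Let $w(x)=x^{\kappa_1-1}+x^{\kappa_2-1}$, with $\kappa_1,\kappa_2$ as in the definition of admissibility. Treating $y\le x$ and $y\ge x$ separately, one finds
\begin{equation}\label{majorant}
K(x,y)\int\omega|e_{x,y}|\dd u+x|\ell_\omega(x,y)|\le CK(x,y)(x\wedge y)\big(w(x)+w(y)\big).
\end{equation}

We begin in the original variables, with $h_t=f_t-g_t$, $H_t=\bar f_t-\bar g_t$ and $F_t=\frac12(f_t+g_t)$. By \eqref{majorant} and Lemma~\ref{L:int}, the functions
\[
Z_t(u)=\iint K(x,y)e_{x,y}(u)\,h_t(\mathrm dx)F_t(\mathrm dy)
\]
are bounded in $L^1(\omega\dd u)$, locally uniformly in $t$. Use \eqref{weak} with $\varphi=\int_0^x\zeta$, where $\zeta$ is bounded with compact support. By the symmetry of $KD\varphi$ this gives $H_t=H_1+\int_1^tZ_r\dd r$. Consequently $\partial_t|H_t|=Z_t\sgn H_t$ almost everywhere.

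It follows that
\[
E(\log t)=t^{v(\rho-1)}\int|H_t(x)|\,\omega(x/t^v)\dd x
\]
is locally absolutely continuous. We differentiate and return to self-similar variables, writing $h=\hat f_t-\hat g_t$. With $\zeta=\omega\sgn H$ and $\Phi_y(x)=K(x,y)\int\zeta e_{x,y}\dd u$, the result is
\begin{equation}\label{Eprime}
E'(\tau)=-v\int|H|\big(x\omega'+(1-\rho)\omega\big)\dd x+\iint\Phi_y(x)\,h(\mathrm dx)F(\mathrm dy).
\end{equation}

The function $\Phi_y$ is locally Lipschitz, and
\[
\Phi_y'(x)=K(x,y)\big(\zeta(x+y)-\zeta(x)\big)+\partial_xK(x,y)\int\zeta e_{x,y}\dd u .
\]
Since $H\zeta=|H|\omega$ and $|\zeta|\le\omega$, we obtain
\begin{equation}\label{kato}
H(x)\Phi_y'(x)\le|H(x)|\ell_\omega(x,y)-K(x,y)\omega(x+y)\big(|H(x)|-H(x)\sgn H(x+y)\big).
\end{equation}
Furthermore, for $0<\delta<R$,
\[
\int_{(\delta,R]}\Phi_y\,h(\mathrm dx)=\Phi_y(\delta)H(\delta)-\Phi_y(R)H(R)+\int_\delta^RH\Phi_y'\dd x .
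\]
Lemma~\ref{L:int} applies to the pair of measures $|H(x)|x^{-1}\dd x$ and $F$. By \eqref{majorant}, both $|H\ell_\omega|$ and $|H\Phi_y|/x$ are therefore integrable with respect to $\mathrm dx\,F(\mathrm dy)$. In particular, for $F$-almost every $y$ the boundary terms tend to zero along suitable sequences $\delta\to0$ and $R\to\infty$.

We insert \eqref{kato} and pass to the limit along these sequences, using monotone convergence for the last term of \eqref{kato}. Integrating in $y$, we bound the last term of \eqref{Eprime} by $\iint|H|\ell_\omega\dd x\,F(\mathrm dy)-\DD$. \qed

\section{Power weights -- Proof of Propositions~\ref{P:exist} and \ref{P:heavy}}\label{S:power}

For $\kappa\in(\beta,1)$ let $\omega_\kappa(x)=x^{\kappa-1}$, and define $L>1$ by $4L^{\kappa-1}=1-\beta/\kappa$. For $F\in\CC$ put
\[
\Lambda_F(x)=\int_{y\ge Lx}K(x,y)F(\mathrm dy),\qquad
\Gamma_F(x)=\frac2\kappa\int_{y<Lx}|x\partial_xK(x,y)|\Big(1\wedge\frac yx\Big)^\kappa F(\mathrm dy).
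\]
Let $\Gamma$ be the supremum of $\Gamma_F(x)$ over $x>0$ and $F\in\CC$.

\begin{lemma}\label{L:power}
For $F\in\CC$ we have
\begin{equation}\label{powerest}
\LL_F\omega_\kappa\le\Big[-v(\kappa-\rho)+\Gamma_F-\tfrac12\big(1-\tfrac\beta\kappa\big)\Lambda_F\Big]\omega_\kappa .
\end{equation}
The number $\Gamma$ obeys the two bounds stated in Proposition~\ref{P:heavy}. Moreover $\Gamma_F(x)\to0$ as $x\to\infty$, uniformly in $F\in\CC$.
\end{lemma}

\begin{proof}
With $Y=y/x$ we have
\[
\frac{\ell_{\omega_\kappa}(x,y)}{\omega_\kappa(x)}=K\big((1+Y)^{\kappa-1}-1\big)+|x\partial_xK|\,\frac{(1\wedge Y)^\kappa+(1+Y)^\kappa-(1\vee Y)^\kappa}{\kappa}.
\]
The first term is negative. The last fraction is at most $\frac2\kappa(1\wedge Y)^\kappa$, and for $Y\ge1$ it is also at most $\frac1\kappa+Y^{\kappa-1}$. For $Y\ge L$ the whole expression is thus bounded by
\[
K\big(-1+\beta/\kappa+2Y^{\kappa-1}\big)\le-\tfrac12(1-\beta/\kappa)K .
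\]
This proves \eqref{powerest}.

By \eqref{Kup},
\begin{equation}\label{near}
K(x,y)(1\wedge Y)^\kappa\le2L\,y^\lambda(1\wedge Y)^{\kappa-\beta}\qquad\text{for }Y<L .
\end{equation}
Summing \eqref{block} with $s=\lambda$ gives $\Gamma\le C(\beta_1,\kappa)$, since $L$ and $C_0$ increase with $\beta$. If \eqref{K3} holds with $\eps\le1/L$, the region $Y<\eps$ contributes at most $C\eps^{\kappa-\beta}$, and the region $\eps\le Y<L$ at most $C\eps$. For $\eps>1/L$ the second bound follows from the first. Finally, \eqref{block} with $s=\lambda+s'$ and $0<s'<\min\{\rho-\lambda,\kappa-\beta\}$ gives $\Gamma_F(x)\le Cx^{-s'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:exist}]
Take $\kappa\in(\beta,\rho)$, so that $\omega=\omega_\kappa$ is admissible. Proposition~\ref{P:diff} and Lemma~\ref{L:power} give $E'\le CE$. Hence the solution is unique and each $S_\tau$ is Lipschitz on $\CC$. The semigroup property follows from scale invariance. The orbits are weakly continuous, and hence continuous in $\|\cdot\|_\omega$ because $\CC$ is compact.

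By Lemma~\ref{L:C}, the tail functions of the elements of $\CC$ form a translate of a compact convex subset of $L^1(\omega\dd x)$. By Schauder's theorem $S_{2^{-n}}$ has a fixed point $g_n$. An accumulation point $g$ of $(g_n)$ is fixed by $S_\tau$ for all dyadic $\tau$, and so for all $\tau\ge0$. Thus $\RR_{1/t,t^{-v}}g$ is a solution on $[1,\infty)$, and by scale invariance on $(0,\infty)$. The normalisation in \eqref{profile} follows from \eqref{defC}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:heavy}]
The weight $\omega_\kappa$ need not be admissible, so we modify it at infinity. Choose $\kappa'$ with $\rho<\kappa'<\min\{\kappa,\rho+\gamma/2\}$, and for $X>0$ let
\[
\omega=\min\{\omega_\kappa,\,X^{\kappa-\kappa'}\omega_{\kappa'}\}.
\]
This weight is admissible. If $\omega\le\tilde\omega$ everywhere and $\omega=\tilde\omega$ near $x$, then $\LL_F\omega(x)\le\LL_F\tilde\omega(x)$. For $x<X$, Lemma~\ref{L:power} therefore gives
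\[
\LL_F\omega\le-\big(v(\kappa-\rho)-\Gamma\big)\omega .
\]
For $x>X$ the same lemma, applied to $\kappa'$, gives $\LL_F\omega\le-\frac12v(\kappa'-\rho)\omega$ if $X$ is large. So $\LL_F\omega\le-c\omega$ almost everywhere for all $F\in\CC$, and Proposition~\ref{P:diff} yields \eqref{attract}.
\end{proof}

\section{Lower bounds for the profile -- Proof of Proposition~\ref{P:lower}}\label{S:lower}

In this section all constants depend only on $\beta$ and $A$, unless we say otherwise. In particular they do not depend on $\alpha$. Note that $v\le2$, that $\gamma\ge(1-\beta)/8$, and that $C_1$ depends only on $\beta$. We write $p=p_g$.

\subsection{The profile equation and bounds on compact sets}

Let $\varphi=x\psi$, where $\psi'\in C_c(0,\infty)$ and $\psi$ vanishes for large $x$. Inserting \eqref{profile} into \eqref{weak} and differentiating at $t=1$ gives
\begin{equation}\label{weakprofile}
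v\int\big(x^2\psi'+(1-\rho)x\psi\big)g(\mathrm dx)=\int\psi'J\dd x,\qquad J(x)=\iint_{y\le x<y+z}yK(y,z)g(\mathrm dy)g(\mathrm dz).
\end{equation}
Since $\int x\psi\,g(\mathrm dx)=-\int\psi'p\dd x$ and $\psi'$ is arbitrary, $g$ has a density and
\begin{equation}\label{profeq}
vx^2g(x)=v(1-\rho)p(x)+J(x).
\end{equation}

\begin{remark}\label{R:def}
In \cite{NTV15} a profile is defined as a non-negative solution of \eqref{profeq} with $\rho=1$ and finite mass. Dividing by $x$ and integrating gives $\iint yK\log(1+z/y)gg<\infty$, and so $\iint K(y\wedge z)gg<\infty$. Every test function has the form $x\psi$ with $|\psi'|\le C/x$, so \eqref{weakprofile} holds for all of them. Hence such a solution with mass one is a $1$-profile in our sense.
\end{remark}

We have $2\min\{x,R/2\}-\min\{x,R\}\le x\one_{\{x\le R\}}$. Thus by \eqref{defC}
\[
p(R)\ge2m_g(R/2)-m_g(R)\ge R^{1-\rho}\Big(2^\rho\big(1-C_1(R/2)^{-\gamma}\big)-1\Big).
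\]
As $2^\rho\ge2^{3/4}>\frac32$, there is $R_0>1$ with $p(R_0)\ge\frac12$. By \eqref{defC} there is also $r_0<1$ with $p(r_0)\le\frac14$. Both depend only on $\beta$. Hence $g([r_0,R_0])\ge1/(4R_0)$, which is (a).

By (a) there is $x_0\in[r_0,R_0]$ with $g([x_0,\frac54x_0])\ge c$. Restricting the integral $J$ to $y,z\in[x_0,\frac54x_0]$, we see from \eqref{profeq} that $g\ge c'$ on $(\frac54x_0,2x_0)$. This interval contains $[\frac32x_0,\frac{15}8x_0]$, so the argument can be repeated with $\frac32x_0$ in place of $x_0$. Successive intervals overlap, and they cover $[2R_0,R]$ after a number of steps bounded in terms of $R/r_0$. This proves (b).

If $\alpha=0$, then $K(x,y)\ge y^\lambda/A$ for $x\le y$, and (c) follows from (a).

\subsection{Kernels of class I}

Let $\alpha>0$. By homogeneity $A^{-1}(x/y)^\alpha y^\lambda\le K(x,y)\le A(x/y)^\alpha y^\lambda$ for $x\le y$. Define the continuous functions
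\[
k(x)=\int_x^\infty(x/y)^\alpha y^\lambda g(y)\dd y,\qquad N(x)=x^{\lambda-1}p(x)\le C_0 .
\]
The integral in (c) is at least $A^{-1}L^{-\alpha}k(Lx)$. It thus suffices to show that
\begin{equation}\label{goal}
k(x)\ge c\qquad\text{for }0<x\le r_0 .
\end{equation}
The idea is that $N$ grows towards the origin wherever $k$ is small. Since $N$ is bounded above and below, $k$ cannot be small on a long interval.

\medskip
\textbf{Step 1: $k\le C$.} Let $s=\lambda-\alpha$ and $T=\int_x^\infty y^sg\dd y$, which is finite by \eqref{block}. By \eqref{profeq},
\[
vT\ge\int_x^\infty u^{s-2}J(u)\dd u\ge\iint_{x\le y\le z}yK(y,z)g(y)g(z)\int_y^{2y}u^{s-2}\dd u\dd y\dd z\ge\frac{x^\alpha T^2}{16A}.
\]
Here we used $\int_y^{2y}u^{s-2}\dd u\ge y^{s-1}/8$ and $K(y,z)\ge x^\alpha z^s/A$. Hence $k(x)=x^\alpha T\le32A$.

\medskip
\textbf{Step 2: growth of $N$.} We claim that $N>0$, and that for $0<x_1<x_2$
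\begin{equation}\label{growth}
v\log\frac{N(x_1)}{N(x_2)}\ge\log\frac{x_2}{x_1}-C_2\int_{x_1}^{x_2}k(x)\frac{\mathrm dx}x-C_2 .
\end{equation}
Assume first that $p(x_1)>0$. Since $p'=xg$ and $v(\rho-\lambda)=1$, equation \eqref{profeq} reads
\[
vx(\log N)'=J/p-1 .
\]
We split $J=J_1+J_2$ according to whether $z\ge x/2$ or $z<x/2$.

In $J_1$ we have $y\le x\le2z$, and so $K(y,z)\le Cx^\alpha z^{\lambda-\alpha}$. Thus $J_1(x)\le Cp(x)k(x/2)$.

In $J_2$ we have $z<x/2<y$, and so $K(y,z)\le Ay^\lambda$. For fixed $y$ and $z$ the variable $x$ lies in $[y,y+z)$, where $xp(x)\ge yp(y)$. Therefore
\[
\int_{x_1}^{x_2}\frac{J_2}{p}\frac{\mathrm dx}x\le A\int_{x_1/2}^{x_2}\frac{y^\lambda g(y)}{p(y)}\int_0^yzg(z)\dd z\dd y
\le A\int_{x_1/2}^{x_2}y^\lambda g\dd y\le C\int_{x_1/4}^{x_2}k\frac{\mathrm dx}x .
\]
Points with $p(y)=0$ do not contribute. The last inequality follows by integrating $k(x)\ge\frac12\int_x^{2x}y^\lambda g\dd y$.

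By Step 1 the interval $[x_1/4,x_1]$ contributes at most a constant, and \eqref{growth} follows. It shows that $p(x_1)$ cannot tend to zero as $x_1$ decreases to a positive number. Since $p$ is continuous, $p>0$ everywhere.

\medskip
\textbf{Step 3: $N\ge e^{-C/\alpha}$ on $(0,R_0]$.} Let $\eta>0$ be a small constant with $\eta\le N(R_0)$. This is possible because $p(R_0)\ge\frac12$. Suppose that $N(x_1)<\eta\alpha$ for some $x_1<R_0$, and let $x_2\in(x_1,R_0]$ be the first point at which $N=\eta\alpha$.

For $y\in[x_1,x_2]$ we have $\int_{y/2}^yu^\lambda g\dd u\le4N(y)\le4\eta\alpha$. Given $x\in[x_1,x_2]$, we sum this over the points $y_j=2^{-j}x_2>x$, $j\ge0$. With Step 1 we get
\[
k(x)\le(x/x_2)^\alpha k(x_2)+4\eta\alpha\sum_j(2x/y_j)^\alpha\le C(x/x_2)^\alpha+C\eta ,
\]
because the geometric sum is at most $C/\alpha$. Hence
\[
\int_{x_1}^{x_2}k\frac{\mathrm dx}x\le\frac C\alpha+C\eta\log\frac{x_2}{x_1}.
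\]
Fix $\eta$ so small that $C_2C\eta\le1$. Then \eqref{growth} gives $N(x_1)\ge\eta\alpha e^{-C/\alpha}$. This proves the claim, with a larger $C$.

\medskip
\textbf{Step 4: proof of \eqref{goal}.} By (a) there is a constant $c_2\in(0,1/(2C_2)]$ with $k(r_0)\ge c_2$. Suppose that $k(x_1)<c_2$ for some $x_1<r_0$, and let $x_2\in(x_1,r_0]$ be the first point at which $k=c_2$. By \eqref{growth} and Step 3,
\[
\frac12\log\frac{x_2}{x_1}\le C_2+v\log\big(C_0e^{C/\alpha}\big)\le\frac{C_3}\alpha .
\]
Since $x^{-\alpha}k(x)$ is non-increasing, $k(x_1)\ge(x_1/x_2)^\alpha k(x_2)\ge c_2e^{-2C_3}$. \qed

\section{Exponents close to one -- Proof of Proposition~\ref{P:light}}\label{S:harris}

Let $c_0,r_0,R_0$ be as in Proposition~\ref{P:lower}, and put
\[
c_1=\frac{1-\beta}4,\qquad\theta=\min\Big\{\frac{1-\beta}{40},\frac{c_0c_1}{48}\Big\},\qquad V_\pm(x)=x^{\pm\theta},\qquad V=V_-+V_+ .
\]
We use the notation of Section~\ref{S:power} with $\kappa=1-\theta$. Then $\omega_\kappa=V_-$ and $\frac12(1-\beta/\kappa)\ge c_1$. Let $\rho\in[1-\theta,1]$. Constants again depend only on $\beta$ and $A$.

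If $\alpha>0$, then \eqref{K2} and \eqref{K3} give $A\eps^\alpha\ge K(\eps,1)\ge2\eps^\eps\ge1$. Thus $\alpha\le\log A/\log(1/\eps)$. For small $\eps$ we therefore have
\[
|\lambda|\le\tfrac18,\qquad\alpha\le\tfrac18,\qquad L^\alpha\le2,\qquad\eps\le1/L,\qquad\Gamma\le\theta .
\]
Since $\gamma/2\ge(1-\beta)/16>2\theta$, we have $1+\theta<\rho+\gamma/2$. So the weight
\[
\omega=V+B
\]
is admissible for every $B>0$. We apply Proposition~\ref{P:diff} to an orbit $S_\tau f$ and the stationary point $g$. Then $F\in\CC$ and $F\ge g/2$. Writing $\Lambda=\Lambda_F$, we obtain from Proposition~\ref{P:lower}(c) that
\begin{equation}\label{Lam}
\Lambda(x)\ge c_0/4\quad\text{and hence}\quad\tfrac14c_1\Lambda(x)\ge3\theta\qquad\text{for }x\le r_0/L .
\end{equation}

\subsection{The drift estimate}

\begin{lemma}\label{L:drift}
There is $C_*=C_*(\beta,A)$ such that, for every $B>0$ and $\eps\le\eps(\beta,A,B)$,
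\[
\LL_F\omega\le-\tfrac\theta2V+C_* .
\]
\end{lemma}

\begin{proof}
We treat the three summands of $\omega$ separately. By \eqref{powerest} and $v\le2$,
\begin{equation}\label{Vminus}
\LL_FV_-\le(3\theta-c_1\Lambda)V_- .
\end{equation}

Next, $(x+y)^\theta-x^\theta\le(1\wedge\frac yx)(x+y)^\theta$ and $\int V_+|e_{x,y}|\dd u\le2(x\wedge y)(x+y)^\theta$. Hence
\begin{equation}\label{Vplus}
\LL_FV_+\le-\tfrac\theta2V_++6U,\qquad U(x)=\int K(x,y)\Big(1\wedge\frac yx\Big)(x\vee y)^\theta F(\mathrm dy).
\end{equation}
By \eqref{Kup}, and by \eqref{block} with $s=\lambda+\theta$ for $y\le x$ and $s=\rho$ for $y>x$, we have
\begin{equation}\label{U1}
U(x)\le C\big(1+x^{\lambda+\theta-\rho}\big)\qquad\text{for all }x>0,
\end{equation}
where the exponent is negative. For small $x$ we claim that
\begin{equation}\label{U2}
U(x)\le C\Lambda(x)\qquad\text{for }x\le r_0/L .
\end{equation}
Indeed, the region $y<Lx$ contributes at most a constant by \eqref{near}, and so at most $C\Lambda(x)$ by \eqref{Lam}. The region $Lx\le y\le R_0$ contributes at most $R_0\Lambda(x)$. Let $K_*$ be the minimum of $K(x,\cdot)$ on $[r_0,R_0]$. For $y>R_0$ we have $K(x,y)\le(y/r_0)^\beta K_*$. Since $\rho-\beta-\theta\ge(1-\beta)/2$, this region contributes at most $CK_*$. Finally $K_*\le2\Lambda(x)/c_0$ by Proposition~\ref{P:lower}(a). This proves \eqref{U2}.

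For the constant weight we have $\ell_1=2|x\partial_xK|(1\wedge\frac yx)$. We use \eqref{K3} for $\eps x\le y\le x/\eps$ and \eqref{K1} elsewhere. With \eqref{Kup} and \eqref{block} this gives
\begin{equation}\label{const}
\LL_F1\le C\eps^{1-\beta}+2\int_{y>x/\eps}K(x,y)F(\mathrm dy)\le C\eps^{1-\beta}+\min\big\{2\Lambda(x),\,C\eps^{\rho-\beta}x^{\lambda-\rho}\big\}.
\end{equation}

By \eqref{U2} there is $r_1\le r_0/L$, independent of $B$, such that $6U\le\frac14c_1\Lambda V_-$ on $(0,r_1]$. Given $B$, choose $r_2\le r_1$ with $2B\le\frac14c_1r_2^{-\theta}$. In \eqref{const} we use the first entry of the minimum for $x\le r_2$ and the second for $x>r_2$. If $\eps$ is small, depending on $B$, this gives
\[
B\,\LL_F1\le1+\tfrac14c_1\Lambda V_-\one_{\{x\le r_1\}} .
\]
We add \eqref{Vminus} and \eqref{Vplus}. For $x\le r_1$ we obtain from \eqref{Lam}
\[
\LL_F\omega\le\big(3\theta-\tfrac12c_1\Lambda\big)V_--\tfrac\theta2V_++1\le-\tfrac\theta2V+1 .
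\]
For $x>r_1$ we obtain $\LL_F\omega\le3\theta V_--\frac\theta2V_++6U+1$. There $V_-$ and, by \eqref{U1}, $U$ are bounded independently of $B$.
\end{proof}

\subsection{Cancellation at sizes of order one}

Choose $R\ge2R_0$ such that $\frac\theta2V\ge4C_*$ outside $I=[1/R,R]$. If $x\in I$ and $u\in[2R,3R]$, then $u-x\in[R,3R]$. By Proposition~\ref{P:lower}(b) and \eqref{K1} there is $c_3=c_3(\beta,A)>0$ such that
\[
\tfrac12K(x,u-x)g(u-x)\ge c_3\qquad\text{for almost all }(x,u)\in I\times[2R,3R].
\]
We now fix $B=2C_*/(c_3R)$, and then $\eps$ according to Lemma~\ref{L:drift}.

The integrand of $\DD$ is non-negative, $F\ge g/2$ and $\omega\ge B$. Therefore
\[
\DD\ge c_3B\int_{2R}^{3R}\int_I\big(|H(x)|-H(x)\sgn H(u)\big)\dd x\dd u\ge2C_*\Big(\int_I|H|\dd x-\Big|\int_IH\dd x\Big|\Big).
\]
Since $\rho+\gamma/2>1$, Lemma~\ref{L:C} gives $\int_0^\infty H\dd x=0$. Hence $|\int_IH|\le\int_{I^c}|H|$. Proposition~\ref{P:diff} and Lemma~\ref{L:drift} now yield
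\[
E'\le\int_I|H|\big(-\tfrac\theta2V-C_*\big)\dd x+\int_{I^c}|H|\big(-\tfrac\theta2V+3C_*\big)\dd x\le-\frac\theta8\int_0^\infty|H|V\dd x .
\]
Since $\omega\le(1+B)V$, this proves \eqref{attract} with $c=\theta/(8(1+B))$. \qed

\end{document}
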